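\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,tikz-cd,enumerate}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage[sc, small, center]{titlesec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\C{\mathbb{C}} \def\F{\mathbb{F}}
\def\bS{\mathbb{S}} \def\bT{\mathbb{T}} \def\G{\mathcal{G}} \def\cO{\mathcal{O}}
\def\Eis{\mathsf{E}} \def\CP{\mathbb{C}P^\infty}
\def\tmf{\mathrm{tmf}} \def\Tmf{\mathrm{Tmf}} \def\TMF{\mathrm{TMF}} \def\Ell{\mathrm{Ell}}
\def\THH{\mathrm{THH}} \def\TC{\mathrm{TC}} \def\can{\mathrm{can}} \def\triv{\mathrm{triv}}
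\def\MString{\mathrm{MString}} \def\MSpin{\mathrm{MSpin}}
\def\Lone{L_{K(1)}} \def\Ltwo{L_{K(2)}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\begin{center}
{\bf TWO-VECTOR BUNDLES AND TOPOLOGICAL MODULAR FORMS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 8mm

\begin{abstract}
We construct a map of $E_\infty$-rings from $K(ku)$, the cohomology theory of virtual 2-vector bundles, to the spectrum $\tmf[1/6]$ of topological modular forms. On gerbes it is given by the string orientation, and it sends Ausoni's higher Bott element at $p$ to a unit multiple of the Eisenstein series of weight $p+1$. No such map exists unless both $2$ and $3$ are inverted.
\end{abstract}

\tableofcontents

\footnotetext{2020 Mathematics Subject Classification 55N34, 19D55}

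\section{Introduction}

Elliptic cohomology was defined in \cite{LRS} by means of formal group laws, and its universal form $\tmf$ was later built by obstruction theory \cite{TMF}. Neither definition says which geometric objects ought to have classes in the theory. Segal \cite{Segal} and Stolz and Teichner \cite{ST} proposed 2-dimensional field theories, and over the complex numbers there are now several models in this spirit. For instance, Spong \cite{Spong}, following Rezk, builds equivariant elliptic cohomology from the 2-loop groupoid of principal bundles on tori. The goal that he points to is a geometric interpretation over the integers, for which the geometric constructions have to be linked to the homotopy-theoretic ones. The essential difficulty lies at the supersingular curves, which are invisible over $\C$.

There is a well-known geometric theory which is defined over the integers and has the right chromatic height. Baas, Dundas and Rognes \cite{BDR} introduced 2-vector bundles, whose transition functions are matrices of vector spaces, as candidate cocycles for elliptic cohomology. Virtual 2-vector bundles are classified by the algebraic K-theory $K(ku)$ of connective complex K-theory \cite{BDRR}. The calculations of Ausoni and Rognes \cite{AR02} and Ausoni \cite{Ausoni} show that $K(ku)$ is $v_2$-periodic in the way that $\tmf$ is, and it is called a form of elliptic cohomology for that reason. To our knowledge, however, no map from $K(ku)$ to $\tmf[1/N]$, or to the theory of \cite{LRS}, has been constructed.

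Two links were known. First, a gerbe is a 2-vector bundle of rank one and also determines a unit in $\tmf$, so there are ring maps
\begin{equation}\label{span}
K(ku) \longleftarrow \Sigma^\infty_+K(\Z,3) \xrightarrow{\ \gamma\ } \tmf,
\end{equation}
the second coming from the string orientation \cite{ABG,LSW}. Second, at a single prime, the chromatic Nullstellensatz \cite{BSY} gives a ring map from $K(ku)$ to a height two Lubin--Tate theory over some algebraically closed field. It gives no control over the field, the automorphisms of the supersingular curve, or the ordinary locus.

In this paper we determine exactly where $\gamma$ extends from gerbes to all 2-vector bundles.\\

\noindent{\bf Summary of the construction.} Fix a prime $p\geq5$, let $W$ be the Witt vectors of $\overline{\F}_p$, and let $ku_W$ be the corresponding unramified extension of $ku^\wedge_p$. The $p$-adic part of our map factors through the topological cyclic homology $\TC(ku_W)$. By chromatic fracture, it consists of a map at height two, a map at height one and a homotopy between them.

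At height two, let $E$ be the Lubin--Tate theory of a supersingular curve. The $C_p$-Tate construction of its connective cover has height one. The trace takes the K-theory of a closely related ring to functions on the punctured formal group which are invariant under multiplication by $p$. We embed these functions in a ring of Hahn series, where the derived invariants are just the constants $E$. The embedding needs a coordinate on which the automorphisms of the curve act linearly, so their number must be prime to $p$.

At height one, a map comes from the Galois theory of $W[1/p]$. It has no visible relation to the map at height two. The homotopy is supplied by a rigidity theorem (Corollary \ref{rigid}).\\

\noindent RIGIDITY THEOREM. {\em Let $p\geq5$. Any two maps of $E_\infty$-rings from $\TC(ku_W)$ to $\Lone\Ltwo\tmf$ are homotopic.}\\

\noindent The ring which classifies homotopies between two such maps is a deformation of a shuffle algebra, and we prove that it is a free $K(1)$-local $E_\infty$-algebra on certain Lyndon words. A simpler form of the same argument glues the primes together.\\

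\noindent{\bf Main results.} Write $\Ell=\TMF_1(2)$ for the elliptic cohomology of \cite{LRS}, in which only $2$ is inverted. The following is Theorem \ref{main}.\\

\noindent THEOREM A. {\em There are maps of $E_\infty$-rings
\[
\Phi:K(ku)\longrightarrow\tmf[1/6]\qquad\text{and}\qquad\Phi:K(ku)\longrightarrow\Ell
\]
whose restrictions to $\Sigma^\infty_+K(\Z,3)$ are given by $\gamma$.}\\

Thus every virtual 2-vector bundle on a space $X$ has a class in $\tmf[1/6]^0(X)$, compatibly with pullbacks, sums, tensor products, transfers and power operations. The next theorem (Corollary \ref{nogo}) shows that the result for $\tmf$ is sharp.\\

\noindent THEOREM B. {\em At $p=2$ and $p=3$, no map of spectra $K(ku)\to\Ltwo\tmf$ preserves the unit. Hence there is a ring map $K(ku)\to\tmf[1/N]$ if and only if $6$ divides $N$.}\\

Propositions \ref{bott} and \ref{character} describe what $\Phi$ does. Let $V(1)=\bS/(p,v_1)$, and let $\Eis_k$ be the Eisenstein series of weight $k$ with constant term $1$.\\

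\noindent THEOREM C. {\em Let $p\geq 5$.}
\begin{enumerate}[(i)]
\item {\em The map $\Phi$ sends the higher Bott element $b\in V(1)_{2p+2}K(ku)$ to a unit multiple of $\Eis_{p+1}$. It makes $V(1)_*\tmf$ a free $\F_p[b]$-module of rank $(p^2-1)/24$.}
\item {\em Let $\rho$ be a 2-representation of a finite group. At each supersingular curve, the Hopkins--Kuhn--Ravenel character of $\Phi(\rho)$ is the 2-character of $\rho$, restricted to the $p$-primary part of the 2-loop groupoid.}
\end{enumerate}

We do not claim that $\Phi$ is unique, and we do not treat level structures at the prime $2$. Nor does $\Phi$ give a cocycle description of all of $\tmf[1/6]$. Like the map from the algebraic to the topological K-theory of $\C$, it is zero on homotopy groups in positive degrees, and it is detected with finite coefficients or on classifying spaces.\\

\noindent{\bf Relationship to earlier work.} We rely on the purity theorem \cite{LMMT,CMNN}, on cyclotomic redshift \cite{BMCSY}, and on the description of $\THH(\Z)$ by Devalapurkar and Raksit \cite{DR}. The last authors computed $\Lone K(ku^\wedge_p)$ as a spectrum, and what we add at height one is the analysis of its power operations. The use of the Tate construction to produce height in algebraic K-theory is due to Yuan \cite{Yuan}. Our use of Lyndon words is modelled on Hazewinkel's generators for the quasisymmetric functions \cite{Haz}. Theorem B is a short deduction from a calculation of Hahn, Raksit and Wilson \cite{HRW}; see \cite{AKAR} for closely related 2-primary results on $K(ko)$. Given Theorem A, part (ii) of Theorem C is an instance of the parallel between the two character theories found by Ganter and Kapranov \cite{GK}.\\

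\noindent{\bf Outline of the paper.} Section \ref{s2} introduces the maps \eqref{span} and states the results that we quote. Section \ref{s3} constructs the map at height two. Section \ref{s4} proves the rigidity theorem and constructs the map at height one. In Section \ref{s5} we assemble these and prove the main results. The verification that $\gamma$ is nondegenerate at each supersingular curve is postponed to Section \ref{primproof}.\\

\noindent{\bf Notation and conventions.} Ring spectra and their maps are always $E_\infty$, and we call them rings and ring maps. A spectrum is even if its odd homotopy groups vanish. We write $\bS[X]$ for $\Sigma^\infty_+X$, $\bT$ for the circle group and $T(n)$ for a $v_n$-telescope. The prime $p$ is odd, except in Section \ref{small} and in parts (i)--(v) of Theorem \ref{quoted}. Cyclotomic spectra, Tate constructions and $\TC$ are implicitly $p$-completed.

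\section{Basic ingredients}\label{s2}

\subsection{Gerbes}

Put $\G:=\bS[K(\Z,3)]$. Delooping the inclusion of line bundles $\CP\to\GL_1(ku)$ gives infinite loop maps $K(\Z,3)\to B\GL_1(ku)\to\GL_1K(ku)$, and so a ring map $\G\to K(ku)$. On the other side, the fibre sequence $K(\Z,3)\to B\mathrm{String}\to B\mathrm{Spin}$ gives a commutative square of Thom spectra
\begin{equation}\label{thom}
\begin{tikzcd}
\G\ar[r]\ar[d]&\MString\ar[d]\\
\bS\ar[r]&\MSpin.
\end{tikzcd}
\end{equation}
The map $\gamma:\G\to\tmf$ is the top arrow followed by the string orientation \cite{AHR,ABG}. All algebras over $K(ku)$ or $\tmf$ are regarded as $\G$-algebras by these maps.

The unit $\bS\to\G$ is a $K(1)$-equivalence \cite{RW}. After $K(2)$-localisation, the augmentation $\bS[B^2C_p]\to\bS$ is the localisation at an idempotent $\varepsilon$ \cite[\S4]{CSY}. We also write $\varepsilon$ for its image in $\pi_0\Ltwo\G$ under the Bockstein $B^2C_p\to K(\Z,3)$. The factor $(\Ltwo\G)[(1-\varepsilon)^{-1}]$ is the $p^\infty$-cyclotomic extension of the $K(2)$-local sphere.

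\begin{definition}
A ring map $f$ from $\G$ to a $K(2)$-local ring is {\em primitive} if $f(\varepsilon)=0$.
\end{definition}

\begin{lemma}\label{divide}
Let $R$ be a $K(2)$-local ring with $\pi_0R$ local. If $f:\G\to R$ is not primitive, then it factors through the map $[p]:\G\to\G$ induced by multiplication by $p$ on $K(\Z,3)$.
\end{lemma}

\begin{proof}
We have $f(\varepsilon)=1$, so the restriction of $f$ to $\bS[B^2C_p]$ factors through the augmentation. The cofibre sequence $\Sigma^2\Z/p\to\Sigma^3\Z\xrightarrow{p}\Sigma^3\Z$ identifies $\G\to\G\otimes_{\bS[B^2C_p]}\bS$ with $[p]$.
\end{proof}

\subsection{Algebraic K-theory and cyclotomic rings}

A cyclotomic ring \cite{NS} is a ring $X$ with a $\bT$-action and an equivariant ring map $\varphi_X:X\to X^{tC_p}$, where $\bT/C_p$ is identified with $\bT$. If $X$ is connective, then $(X^{tC_p})^{h\bT}\simeq X^{t\bT}$, and $\TC(X)$ is the equaliser of
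\[
\can,\ \varphi_X^{h\bT}:X^{h\bT}\longrightarrow X^{t\bT}.
\]
The fibre of $\can$ is $\Sigma X_{h\bT}$. For a ring $R$ we write $\TC(R)$ for $\TC(\THH(R))$.

Let $\bS_W$ be the spherical Witt vectors of $\overline{\F}_p$, that is, the completed colimit of the finite \'etale extensions of $\bS^\wedge_p$. Put $ku_W:=(ku\otimes\bS_W)^\wedge_p$.

\begin{example}\label{trivial}
By \'etaleness, $\THH(\bS_W)$ is $\bS_W$ with the trivial action. Its cyclotomic Frobenius is the Witt vector Frobenius followed by the canonical map $\bS_W\to\bS_W^{tC_p}$; compare \cite[\S IV.1]{NS}. Now let $a$ be a connective ring and let $X=a^{\triv}\otimes\THH(\bS_W)$. Then $X^{h\bT}=X^{\CP}$ and
\[
\varphi_X^{h\bT}=\can\circ\phi,
\]
where $\phi$ is the $a$-algebra endomorphism of $X^{\CP}$ induced by the Frobenius of $\bS_W$ and multiplication by $p$ on $\CP$.
\end{example}

We use the following known results.

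\begin{theorem}\label{quoted}\hfill
\begin{enumerate}[(i)]
\item {\em (Purity \cite{LMMT,CMNN}.)} If a ring map $R\to R'$ is both a $T(1)$-equivalence and a $T(2)$-equivalence, then $K(R)\to K(R')$ is a $K(2)$-equivalence.
\item {\em (\cite{DGM,Mitchell}.)} If $R$ is connective, then the trace $K(R)\to\TC(R)$, which is a ring map, is a $K(2)$-equivalence.
\item {\em (Cyclotomic redshift \cite[Theorem B]{BMCSY}.)} Let $R$ be $K(1)$-local and let $R'=\Lone(R\otimes KU)$. The assembly map, that is, the ring map $K(R)\otimes\G\to K(R')$, induces an equivalence
\[
\big(\Ltwo(K(R)\otimes\G)\big)[(1-\varepsilon)^{-1}]\simeq\Ltwo K(R').
\]
\item {\em (\cite[Theorem 2.7]{CMM}.)} If $a$ and $X$ are connective, then $a\otimes\TC(X)\to\TC(a^{\triv}\otimes X)$ is a $p$-adic equivalence.
\item {\em (\cite{BCM,LMMT}, with \cite{DGM}.)} If $R$ is a connective $\Z$-algebra, then $\TC(R)\to\TC(\pi_0R)$ is a $K(1)$-equivalence.
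\item {\em (\cite[Theorems 0.1.4 and 0.3.2]{DR}.)} Let $p$ be odd and let $j=\tau_{\geq0}\Lone\bS$. There is a map of cyclotomic rings $j^{\triv}\to\THH(\Z)$ such that, for every spectrum $X$ with $\bT$-action, $(j\otimes X)^{t\bT}\to(\THH(\Z)\otimes X)^{t\bT}$ is an equivalence modulo $(p,v_1)$.
\end{enumerate}
\end{theorem}

\subsection{Supersingular curves}

Let $k=\F_{p^2}$. For a formal group $\Gamma$ of height two over a perfect $\F_p$-algebra $L$, let $E(L,\Gamma)$ be the Lubin--Tate theory. By \cite[Theorem 5.0.2]{Lurie}, the space of ring maps from $E(L,\Gamma)$ to an even periodic $K(2)$-local ring $R$ is discrete. It is the set of maps of pairs from $(L,\Gamma)$ to $\pi_0R/(p,v_1)$ with its formal group.

\begin{definition}
A {\em tame pair} $(\Gamma,H)$ consists of a formal group $\Gamma$ over $k$ with $[-p](x)=x^{p^2}$, and a finite group $H$ of automorphisms of $(k,\Gamma)$ which contains $[-1]$ and has order prime to $p$. The group $H$ may act nontrivially on $k$.
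\end{definition}

\begin{lemma}\label{ss}
Let $R=\tmf$ with $p\geq5$, or $R=\Ell$ with $p\geq3$. Then $\Ltwo R$ is a finite product of rings $E(k,\Gamma)^{hH}$ with $(\Gamma,H)$ tame.
\end{lemma}

\begin{proof}
Every supersingular curve has a model $C$ over $k$ with Frobenius endomorphism $-p$ \cite[Lemma 3.21]{BGGP}. Its points of order two are rational, because $-p$ is odd. All geometric isomorphisms between two such models are defined over $k$, and the Galois conjugate of such a model is another one. So $\operatorname{Spec}k$ is a Galois cover of the corresponding component of the reduced supersingular locus of the moduli stack. Its group $H$ is the automorphism group of $(k,C)$, together with the point of order two in the case of $\Ell$. The order of $H$ divides $24$ in the first case and $8$ in the second. The claim is now the description of the $K(2)$-local structure sheaf in \cite[Chapter 12]{TMF}.
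\end{proof}

\section{The construction at height two}\label{s3}

Fix a tame pair $(\Gamma,H)$. Put $E=E(k,\Gamma)$ and $e=\tau_{\geq0}E$. Let $u\in\pi_2E$ be a unit and let $\mathfrak m=(p,u_1)$ be the maximal ideal of $\pi_0E$.

Since $|H|$ is prime to $p$, the projection $(x)\to(x)/(x^2)$ in the ring of functions on $\Gamma$ has an $H$-equivariant $k$-linear section. We may therefore choose the coordinate $x$ so that
\begin{equation}\label{coord}
h(x)=c_hx\quad\text{with }c_h\in k^\times\text{ for all }h\in H,\qquad [p](x)=-x^{p^2}.
\end{equation}
The second formula follows from the first for $h=[-1]$. We lift $x$ to $E^0(\CP)=\pi_0e^{h\bT}$ and write $x=ut$ with $t\in\pi_{-2}e^{h\bT}$.

\subsection{A cyclotomic ring of height one}

Let $X=e^{\triv}\otimes\THH(\bS_W)$. Following \cite[\S IV.4]{NS}, factor its Frobenius as
\[
X\xrightarrow{\ \eta\ }A:=\tau_{\geq0}X^{tC_p}\xrightarrow{\ i\ }X^{tC_p}
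\]
and put $\varphi_A=\eta^{tC_p}\circ i$. Then $\eta$ is an $H$-equivariant map of cyclotomic rings. Write $k'=k\otimes_{\F_p}\overline{\F}_p$, and let $\sigma$ act on $k'$ by the Frobenius of the second factor.

\begin{lemma}\label{tca}
The ring $A$ is $T(2)$-acyclic. The ring $C:=\Ltwo X^{t\bT}$ is an $E$-algebra with $\pi_*(C/\mathfrak m)=k'(\!(x)\!)[u^{\pm1}]$. It has an $H$-equivariant $E$-algebra endomorphism $\sigma$, given modulo $\mathfrak m$ by
\begin{equation}\label{sigma}
\sigma\Big(\sum_r a_rx^r\Big)=\sum_r(-1)^r\sigma(a_r)x^{p^2r},
\end{equation}
such that $\Ltwo\TC(A)$ is the equaliser $C^{h\sigma}$ of $\sigma$ and the identity.
\end{lemma}

\begin{proof}
We have $\pi_*(X^{t\bT}/\mathfrak m)=k'[[x]][t^{\pm1}]$. The $K(2)$-localisation of an $e$-module is obtained by inverting $u=x/t$ and completing at $\mathfrak m$, which gives the description of $C$. The ring $X^{tC_p}$ is the quotient of $X^{t\bT}$ by the $p$-series of $t$, which is $-x^{p^2-1}t$ modulo $\mathfrak m$. So $u$ acts nilpotently on $\pi_*(X^{tC_p}/\mathfrak m)$. Hence $X^{tC_p}$ is $T(2)$-acyclic, and so is its connective cover.

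It follows that $\can_A:A^{h\bT}\to A^{t\bT}$ is a $K(2)$-equivalence, since its fibre is $\Sigma A_{h\bT}$. The map $i^{h\bT}:A^{h\bT}\to X^{t\bT}$ is also a $K(2)$-equivalence, since its cofibre is bounded above. After $K(2)$-localisation, these identify the pair of maps $(\can_A,\varphi_A^{h\bT})$ with $(\mathrm{id},\sigma)$, where
\[
\sigma=i^{h\bT}\circ\can_A^{-1}\circ\eta^{t\bT}.
\]
By naturality of $\can$ we have $\sigma\circ\can_X=i^{h\bT}\circ\eta^{h\bT}=\varphi_X^{h\bT}$. Example \ref{trivial} and \eqref{coord} now give \eqref{sigma} on $k'[[x]]$, and therefore on $k'(\!(x)\!)$.
\end{proof}

\begin{proposition}\label{hahn}
There is an $H$-equivariant ring map $\TC(A)\to E$.
\end{proposition}

\begin{proof}
Let $C_\infty$ be the $K(2)$-local colimit of $C\xrightarrow{\sigma}C\xrightarrow{\sigma}\cdots$. It has an action of $H\times\Z$, with $\Z$ generated by $\sigma$, and there is an equivariant map $C^{h\sigma}\to C_\infty^{h\sigma}$. The endomorphism \eqref{sigma} is injective and its image consists of the $p^2$th powers. So $L:=\pi_0(C_\infty/\mathfrak m)$ is perfect. Since $C_\infty$ is complete and $C_\infty/\mathfrak m$ is even, $C_\infty$ is even and $(p,u_1)$ is a regular sequence on it. The universal property of Lubin--Tate theory then gives $C_\infty\simeq E(L,\Gamma)$.

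Let $L'$ be the ring of Hahn series $\sum a_rx^r$, with $a_r\in k'$ and $r\in\Z[1/p]$, whose support is well ordered. It is a product of two perfect fields. Because $k^\times$ is uniquely $p$-divisible, $c^r$ is defined for $c\in k^\times$ and $r\in\Z[1/p]$. So \eqref{sigma} and the rule $h(a_rx^r)=h(a_r)c_h^rx^r$ define an action of $H\times\Z$ on $L'$. The inclusion of $k'(\!(x)\!)$ extends to an equivariant map $L\to L'$. By the universal property again, we get $H$-equivariant ring maps
\[
\TC(A)\longrightarrow C^{h\sigma}\longrightarrow E(L',\Gamma)^{h\sigma}\longleftarrow E.
\]

We claim that the last map is an equivalence. This may be checked modulo $\mathfrak m$, where it says that $\sigma-1$ is surjective on $L'$ with kernel $k$. Write $L'=L'_{<0}\oplus k'\oplus L'_{>0}$ according to the sign of the exponents. On $k'$, the map $\sigma-1$ is surjective with kernel $k$. On $L'_{>0}$ it has the inverse $-\sum_{n\geq0}\sigma^n$. On $L'_{<0}$ it has the inverse $\sum_{n\geq1}\sigma^{-n}$. To see that this last sum is defined, let $S$ be a well-ordered set of negative exponents and let $r<0$. Only finitely many of the sets $p^{-2n}S$ meet $(-\infty,r]$. So their union is well ordered, and each exponent lies in finitely many of them.
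\end{proof}

\subsection{The map from K-theory}

\begin{proposition}\label{sphere}
There is a ring map $K(\Lone\bS_W)\to E^{hH}$.
\end{proposition}

\begin{proof}
For any ring $R$, the ring $\THH(R)$ is the free ring with $\bT$-action on $R$ \cite[Proposition IV.2.2]{NS}. So the space of maps of cyclotomic rings $\THH(R)\to A$ is the equaliser of two maps
\[
\Map(R,A)\rightrightarrows\Map(R,A^{tC_p}),
\]
which are natural in $R$. By the Yoneda lemma, this functor of $R$ is represented by the equaliser of two ring maps $A\rightrightarrows A^{tC_p}$. Let $J$ be the connective cover of that equaliser. It has an $H$-action and an equivariant cyclotomic map $\THH(J)\to A$. The composite $\THH(\bS_W)\to X\to A$ gives an equivariant map $\bS_W\to J$, where $H$ acts trivially on $\bS_W$.

The ring $A^{tC_p}$ is an $A$-algebra, so it is $T(2)$-acyclic by Lemma \ref{tca}. Hence so is $J$, and $J\to\Lone J$ is both a $T(1)$-equivalence and a $T(2)$-equivalence. Theorem \ref{quoted}(i), the trace and Proposition \ref{hahn} now give equivariant ring maps
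\[
K(\Lone\bS_W)\longrightarrow\Ltwo K(\Lone J)\xleftarrow{\ \sim\ }\Ltwo K(J)\longrightarrow\Ltwo\TC(A)\longrightarrow E.\qedhere
\]
\end{proof}

\begin{corollary}\label{two}
Every primitive map $\G\to E^{hH}$ extends to a ring map $\TC(ku_W)\to E^{hH}$.
\end{corollary}

\begin{proof}
Parts (ii), (i) and (iii) of Theorem \ref{quoted} give equivalences of $\G$-algebras
\[
\Ltwo\TC(ku_W)\simeq\Ltwo K(\Lone ku_W)\simeq\big(\Ltwo(K(\Lone\bS_W)\otimes\G)\big)[(1-\varepsilon)^{-1}].
\]
Use Proposition \ref{sphere} on the first tensor factor and the given map on the second.
\end{proof}

\section{The construction at height one}\label{s4}

We keep the tame pair $(\Gamma,H)$ and put $B=\Lone E$. Then $\pi_*B=\cO[u^{\pm1}]$, where $\cO$ is a complete discrete valuation ring with uniformiser $p$ and residue field $\kappa=k(\!(u_1)\!)$. Sums and tensor products of $B$-modules and $\cO$-modules are $p$-completed. An {\em equivariant} $B$-algebra is a $K(1)$-local ring with $H$-action, together with an $H$-equivariant ring map from $B$. An element $m$ of an $\cO$-module with semilinear $H$-action is {\em homogeneous} if $h(m)\in\cO^\times m$ for all $h\in H$.

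\subsection{Power operations}

Let $R$ be a $K(1)$-local ring, possibly without unit. There are natural operations $\psi$ and $\delta$ on $\pi_0R$, with $\psi$ a ring endomorphism and
\[
\psi(y)=y^p+p\,\delta(y).
\]
By McClure's theorem, the homotopy of the free $K(1)$-local $B$-algebra on generators $y_l$ of degree zero is the completed polynomial ring over $\pi_*B$ on the elements $\delta^ny_l$ with $n\geq0$. See \cite{Hopkins} for these facts. We also need the following standard desuspension of $\psi$. Here $\Omega R$ is the nonunital ring $0\times_R0$.

\begin{lemma}\label{loop}
There is a natural operation $\psi$ on $\pi_{-1}$ of nonunital $K(1)$-local rings such that the isomorphism $\pi_{-1}\Omega R\cong\pi_0R$ commutes with $\psi$.
\end{lemma}

\begin{proof}
Let $D_p$ be the $p$th extended power. There is a $p$-local cofibre sequence $\Sigma D_p(S^{-1})\to D_p(S^0)\to S^0$ whose second map is the transfer. The class in $\pi_0\Lone D_p(S^0)$ which defines $\psi$ has zero transfer \cite{Hopkins}, so it lifts to $\pi_{-1}\Lone D_p(S^{-1})$. The resulting operation has the stated property because the structure map of $\Omega R$ is adjoint to $\Sigma D_p(\Omega R)\to D_p(R)\to R$.
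\end{proof}

\subsection{A criterion for rigidity}

\begin{definition}
An equivariant $B$-algebra $P$ is {\em $\psi$-free} if:
\begin{enumerate}[(i)]
\item $B\to P$ is an isomorphism on even homotopy groups, and $M:=\pi_{-1}P$ is torsion-free, and
\item there are homogeneous elements $m_i\in M$, for $i$ in some set $I$, such that the elements $\psi^rm_i$ with $i\in I$ and $r\geq0$ form a $\kappa$-basis of $M/p$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
If $P$ is $\psi$-free, then any two maps $f_0,f_1:P\to B$ of equivariant $B$-algebras are homotopic.
\end{theorem}

\begin{proof}
Let $\Pi=B\otimes_PB$ be the pushout of $f_0$ and $f_1$. A homotopy from $f_0$ to $f_1$ is the same as a map of equivariant $B$-algebras $\Pi\to B$. We show that $\Pi$ is a free algebra.

{\em Step 1: the bar filtration.} The skeletal filtration of the bar construction has quotients $(\Sigma P/B)^{\otimes n}$, where $P/B$ is the cofibre of the unit. These are even, and are completed sums of copies of $B$. So $\Pi$ is even, and $\pi_0\Pi$ is the completed union of direct summands $\cO=F_0\subset F_1\subset\cdots$ with
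\[
F_n/F_{n-1}=M^{\otimes n}.
\]
This quotient has a topological basis consisting of the words of length $n$ in the letters $\psi^rm_i$. As for any bar construction of commutative rings, the filtration is multiplicative and the induced product of words is the shuffle product. There are no signs, since $\Sigma P/B$ is even.

{\em Step 2: $\psi$ preserves $F_n$, and acts on words letter by letter.} Let $\Pi'$ be the pushout of $f_1$ with itself. The suspension $s:M\to\pi_0\Pi'$ is $\cO$-linear and equivariant, and it identifies $M$ with the first filtration quotient. It is induced by a map of nonunital rings from the fibre of $f_1$ to $\Omega\Pi'$, so it commutes with $\psi$ by Lemma \ref{loop}. In particular $\psi$ is semilinear on $M$, and all letters and words are homogeneous.

Inserting $f_1$ in the middle of $B\otimes_PP\otimes_PB$ gives a ring map $\Pi\to\Pi\otimes_B\Pi'$. This is the usual coproduct of the bar construction. It preserves the filtrations and induces deconcatenation of words. Iterating it gives maps
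\[
\Delta_n:\pi_0\Pi\longrightarrow\pi_0\Pi\otimes(\pi_0\Pi'/\cO)^{\otimes n}
\]
which commute with $\psi$. On associated graded modules, $\Delta_n$ sends a word to the sum of its decompositions into $n+1$ consecutive subwords of which the last $n$ are nonempty. This is injective modulo $p$ on words of length at least $n$, while the target vanishes in filtration less than $n$. Hence the kernel of $\Delta_n$ is $F_{n-1}$, which is therefore preserved by $\psi$. On $F_n/F_{n-1}$ we have
\[
\Delta_n(a_1\cdots a_n)=1\otimes s(a_1)\otimes\cdots\otimes s(a_n),
\]
and so $\psi(a_1\cdots a_n)=\psi(a_1)\cdots\psi(a_n)$.

{\em Step 3: generators.} Choose a total order on $I$ and order the letters $\psi^rm_i$ lexicographically by $(i,r)$. Recall that a nonempty word is Lyndon if it is strictly smaller than its nontrivial cyclic rotations. Write $w^{[n]}$ for the $n$th shuffle power of $w$ divided by $n!$. By Radford's theorem in its integral form \cite[Theorem 6.1]{Reut}, the finite products
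\begin{equation}\label{radford}
\prod_{w\text{ Lyndon}}w^{[n_w]}
\end{equation}
are a $\Z$-basis of the shuffle algebra on any ordered set of letters. The map $\psi$ on letters is strictly order-preserving, so $w$ is Lyndon if and only if $\psi w$ is. Hence each Lyndon word is uniquely of the form $\psi^rl$, where $l$ is a Lyndon word which is not in the image of $\psi$. Let $\Lambda$ be the set of such $l$.

For each $l\in\Lambda$, of length $d$ say, choose $y_l\in F_d$ with leading term $l$. Since $l$ is homogeneous and $|H|$ is invertible, we may average over $H$ to make $y_l$ homogeneous.

Suppose that $y\in F_d$ has leading term $\bar y$, with $d\geq1$. By Step 2 we have $\psi(y)\in F_d$. So $\delta(y)=(\psi(y)-y^p)/p$ lies in $F_{pd}$ and has leading term $-\bar y^{\,p}/p$. The exponent of $p$ in $(p^n)!$ is $1+p+\cdots+p^{n-1}$. It follows by induction that the leading term of $\delta^ny_l$ is $l^{[p^n]}$ times a unit of $\Z_{(p)}$. By Step 2 again, the leading term of $\psi^r\delta^ny_l$ is a unit multiple of $(\psi^rl)^{[p^n]}$. Expanding the exponents $n_w$ in base $p$, we see that the finite products
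\begin{equation}\label{monomials}
\prod_{l\in\Lambda,\ r,n\geq0}(\psi^r\delta^ny_l)^{e_{l,r,n}},\qquad0\leq e_{l,r,n}<p,
\end{equation}
have the elements \eqref{radford} as their leading terms, up to units. They are therefore a $\kappa$-basis of $\pi_0\Pi/p$. But $\psi^r\delta^ny_l\equiv(\delta^ny_l)^{p^r}$ modulo $p$, so the products \eqref{monomials} reduce to the monomials in the elements $\delta^ny_l$, each occurring once. Thus
\[
\pi_0\Pi/p=\kappa[\,\delta^ny_l\mid l\in\Lambda,\ n\geq0\,].
\]

{\em Step 4: conclusion.} Each $\cO y_l$ is a projective module over the twisted group ring of $H$, because $|H|$ is invertible. So its inclusion in $\pi_0\Pi$ is realised by a map $V_l\to\Pi$ of $B$-modules with compatible $H$-action, where $V_l$ is free of rank one over $B$. By Step 3 and McClure's theorem, the equivariant map from the free $K(1)$-local $B$-algebra on $\bigoplus_lV_l$ to $\Pi$ is an equivalence. The zero map $\bigoplus_lV_l\to B$ now gives the required map $\Pi\to B$.
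\end{proof}

\subsection{The computation for $\TC(ku_W)$}

Put $R_1=\bS_W$ and $R_2=ku_W$, and for $\nu=1,2$ let
\[
P_\nu=\Lone(B\otimes\TC(R_\nu)),\qquad D_\nu=\Lone(B\otimes R_\nu).
\]
We give $D_\nu$ the trivial $\bT$-action. Both $R_\nu$ have $\pi_0R_\nu=W$. Let $I_\nu$ be the fibre of the map from $P_\nu$ to $\Lone(B\otimes\TC(W))$. The next lemma is the fibre square of \cite[Theorem 0.4.2]{DR}. We give the argument in order to keep track of the ring structures.

\begin{lemma}\label{fibre}
As a nonunital $B$-algebra with $H$-action, $I_\nu$ is the fibre of $\can:D_\nu^{h\bT}\to D_\nu^{t\bT}$. This identification is compatible with $R_1\to R_2$.
\end{lemma}

\begin{proof}
Let $Y=j^{\triv}\otimes\THH(R_\nu)$ and $Y'=\THH(\Z\otimes R_\nu)$. Theorem \ref{quoted}(vi) gives a map of cyclotomic rings $Y\to Y'$ for which $Y^{t\bT}\to Y'^{\,t\bT}$ is an equivalence modulo $(p,v_1)$. For connective $Z$, the spectrum $Z^{t\bT}/p=\lim_n(\tau_{\leq n}Z)^{t\bT}/p$ is $v_1$-complete. So $Y^{t\bT}\simeq Y'^{\,t\bT}$, and we have a cartesian square of rings
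\[
\begin{tikzcd}
\TC(Y)\ar[r]\ar[d]&\TC(Y')\ar[d]\\
Y^{h\bT}\ar[r]&Y'^{\,h\bT}.
\end{tikzcd}
\]
Localise at $K(1)$. By Theorem \ref{quoted}(iv) and (v), the top row becomes $\TC(R_\nu)\to\TC(W)$. Since $Y'$ is $K(1)$-acyclic, $\can_{Y'}$ becomes an equivalence, and the bottom row becomes $\can_Y$. The maps $j\to B$ and $\THH(R_\nu)\to R_\nu$ give a $\bT$-equivariant ring map $Y\to D_\nu$. We obtain a map of nonunital $B$-algebras from $I_\nu$ to the fibre in the statement. On underlying spectra it is the $K(1)$-localisation of $B\otimes\Sigma Y_{h\bT}\to\Sigma(D_\nu)_{h\bT}$. This is an equivalence because $\THH(R_\nu)\to R_\nu$ is a $K(1)$-equivalence, the ring $K(1)_*R_\nu$ being ind-\'etale over $K(1)_*$.
\end{proof}

\begin{proposition}\label{free}
The equivariant $B$-algebra $P_2$ is $\psi$-free.
\end{proposition}

\begin{proof}
By averaging, choose an $H$-invariant complex orientation $t$ of $B$, and let $x=ut$ for this proof. Then $x$ is homogeneous. The rings $D_\nu$ are even and torsion-free. Put
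\[
N_\nu=\pi_0D_\nu^{t\bT}/\pi_0D_\nu^{h\bT}=\bigoplus_{n\geq1}\pi_0D_\nu\cdot x^{-n}.
\]
By Lemma \ref{fibre}, the homotopy of $I_\nu$ is concentrated in odd degrees and $\pi_{-1}I_\nu=N_\nu$. This isomorphism commutes with $\psi$ by Lemma \ref{loop}, applied to $\Omega D_\nu^{t\bT}\to I_\nu$.

We compute $P_1$ directly. By Theorem \ref{quoted}(iv) and Example \ref{trivial} with $a=\tau_{\geq0}B$, it is the equaliser of
\[
\can,\ \can\circ\phi:D_1^{h\bT}\longrightarrow D_1^{t\bT}.
\]
Here we use that replacing $\tau_{\geq0}D_1$ by $D_1$ does not change homotopy fixed points or homotopy orbits $K(1)$-locally. On $\pi_0D_1=\cO\otimes_{\Z_p}W$, the map $\phi-1$ is surjective with kernel $\cO$. On $x\,\pi_0D_1[[x]]$ it is bijective, since $\phi(x)=[p](x)$ lies in $x\cdot(p,x)$. Hence $\pi_0P_1=\cO$ and $\pi_{-1}P_1=N_1$. The second isomorphism commutes with $\psi$ by Lemma \ref{loop}, applied to $\Omega D_1^{t\bT}\to P_1$.

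The ring $\pi_0D_1/p$ is $\kappa\otimes\overline{\F}_p$. Over it, $\pi_0D_2/p$ classifies isomorphisms between the formal group of $B$, which has height one, and $\widehat{\mathbb G}_m$. So both rings are ind-\'etale over $\kappa$, and the first injects into the second. The maps $P_1\to P_2$ and $I_1\to I_2$ have the same cofibre. Its homotopy is therefore odd, with $\pi_{-1}=N_2/N_1$, and $\pi_{-1}I_2$ surjects onto this group. It follows that $\pi_0P_2=\cO$, and that $M=\pi_{-1}P_2$ lies in an exact sequence of torsion-free modules
\begin{equation}\label{ses}
0\longrightarrow\pi_{-1}P_1\longrightarrow M\longrightarrow N_2/N_1\longrightarrow0.
\end{equation}

Each $\pi_0D_\nu/p$ is spanned by the images of homogeneous elements of $\pi_0D_\nu$. Indeed, elements of $W$ are invariant, and so are the elements of $B_*KU=B_*\otimes_{MU_*}MU_*KU$ which come from $MU_*KU$; we multiply them by powers of $u$. Choose homogeneous $a_s\in\pi_0D_1$, for $s\in S_1$, which reduce to a $\kappa$-basis. Choose homogeneous $a_s\in\pi_0D_2$, for $s\in S_2$, which complete it to a basis of $\pi_0D_2/p$. For $n\geq1$ prime to $p$, let $m_{s,n}\in M$ be the image of $a_sx^{-n}$ under
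\[
N_1=\pi_{-1}P_1\to M\quad\text{if }s\in S_1,\qquad N_2=\pi_{-1}I_2\to M\quad\text{if }s\in S_2.
\]
These elements are homogeneous, and both maps commute with $\psi$. Moreover
\[
\psi^r(a_sx^{-n})\equiv a_s^{p^r}x^{-np^r}\pmod p.
\]
The relative Frobenius of an ind-\'etale $\kappa$-algebra is an isomorphism, so the $p^r$th powers of a basis are again a basis. Every positive integer is uniquely of the form $np^r$. Thus the elements $\psi^rm_{s,n}$ with $s\in S_1$ give a basis modulo $p$ of the left term of \eqref{ses}, and those with $s\in S_2$ give a basis modulo $p$ of the right term.
\end{proof}

\begin{corollary}\label{rigid}
Let $R$ be as in Lemma \ref{ss}. Any two ring maps $\TC(ku_W)\to\Lone\Ltwo R$ are homotopic.
\end{corollary}

\begin{proof}
The target is a finite product of rings $\Lone(E^{hH})=B^{hH}$. A ring map $\TC(ku_W)\to B^{hH}$ is the same as a map of equivariant $B$-algebras $P_2\to B$. Apply Theorem \ref{criterion} and Proposition \ref{free}.
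\end{proof}

\subsection{Existence of a map}

\begin{proposition}\label{one}
There is a ring map $\TC(ku_W)\to\Lone\bS$.
\end{proposition}

\begin{proof}
Let $F=W[1/p]$. By \cite{HM} and Quillen's localisation sequence, there are ring equivalences $\Lone\TC(W)\simeq\Lone K(W)\simeq\Lone K(F)$. So it suffices to find an extension field $F'$ of $F$ for which the unit $\bS\to K(F')$ is a $K(1)$-equivalence.

Let $F''$ be the maximal pro-$p$ extension of $F(\mu_p)$. The cyclotomic character $\Gal(F''/F)\to\Z_p^\times$ is surjective and its kernel is a pro-$p$ group. It has a section, because $\Z_p^\times$ has $p$-cohomological dimension one \cite[I.3.4]{Serre}. Let $F'$ be the fixed field of the image of a section, so that $F'\otimes\Z[\zeta_{p^\infty}]=F''$.

The field $F''$ has no cyclic extension of degree $p$, and it has cohomological dimension at most one since $F$ does \cite[II.3.3]{Serre}. By Thomason's spectral sequence \cite{Thomason}, $\pi_n(\Lone K(F'')/p)$ is $\F_p$ for even $n$ and zero for odd $n$. By \cite[Theorem 1.4]{BCM} we have $\Lone K(F'')\simeq\Lone(KU\otimes K(F'))$. The unit of this $KU^\wedge_p$-algebra is therefore an equivalence, as required.
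\end{proof}

\section{Two-vector bundles and elliptic cohomology}\label{s5}

\subsection{Main results}

\begin{lemma}\label{rational}
Let $Q$ be an even rational $\G$-algebra. The space of $\G$-algebra maps $K(ku)\to Q$ is nonempty and connected.
\end{lemma}

\begin{proof}
Rationally, $\G$ is free on a class $\iota$ of degree $3$. Since $\pi_3Q=0$, all ring maps $\G\to Q$ are homotopic. So the composite $K(ku)\to K_0(ku)\otimes\Q=\Q\to Q$ can be made a $\G$-algebra map.

By the rational fibre sequence $BBU_\otimes\to K(ku)\to K(\Z)$ of \cite{AR12} and Borel's calculation of $K_*(\Z)\otimes\Q$, the positive-degree part of $K_*(ku)\otimes\Q$ is concentrated in odd degrees, and $\iota$ is nonzero in it. Choose an ordered homogeneous basis of this part containing $\iota$. Given two $\G$-algebra maps, form the pushouts
\[
\Pi=Q\otimes_{Q\otimes K(ku)}Q,\qquad\Pi_\G=Q\otimes_{Q\otimes\G}Q.
\]
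The agreement of the two maps on $\G$ is a $Q$-algebra map $\Pi_\G\to Q$, and a homotopy of $\G$-algebra maps is an extension of it to $\Pi$. As in Step 1 of Theorem \ref{criterion}, $\pi_*\Pi$ is even and its associated graded ring is the shuffle algebra over $\pi_*Q$ on the chosen basis. By \eqref{radford}, it is polynomial on lifts of the Lyndon words. The one-letter word $\iota$ lifts to a polynomial generator of $\pi_*\Pi_\G$. So $\Pi$ is a free $\Pi_\G$-algebra, and the extension exists.
\end{proof}

The next proof uses that $\gamma:\G\to\Ltwo\tmf$ is primitive at every odd prime. This is Proposition \ref{primitive} below, whose proof is independent of the rest of this section.

\begin{theorem}\label{main}
For $R=\tmf[1/6]$ and for $R=\Ell$, there is a $\G$-algebra map $\Phi:K(ku)\to R$.
\end{theorem}

\begin{proof}
Let $p$ be a prime which is not inverted in $R$, and form the pullback of $\G$-algebras
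\[
\begin{tikzcd}
\widetilde R_p\ar[r]\ar[d]&\Ltwo R\ar[d]\\
\Lone R\ar[r]&\Lone\Ltwo R.
\end{tikzcd}
\]
Lemma \ref{ss}, Proposition \ref{primitive} and Corollary \ref{two} give a $\G$-algebra map $\TC(ku_W)\to\Ltwo R$. Proposition \ref{one} gives a ring map $\TC(ku_W)\to\Lone R$. By Corollary \ref{rigid}, the two composites to $\Lone\Ltwo R$ are homotopic. The space of ring maps from $\G$ to a $K(1)$-local ring is contractible, so the second map and the homotopy are automatically compatible with $\G$. We obtain a $\G$-algebra map
\[
K(ku)\longrightarrow\TC(ku_W)\longrightarrow\widetilde R_p.
\]
If $R=\Ell$ then $\widetilde R_p=R^\wedge_p$. If $R=\tmf[1/6]$ then $\widetilde R_p=\Tmf^\wedge_p$, the sections over the compactified moduli stack \cite[Chapter 12]{TMF}. Its connective cover is $R^\wedge_p$, and the map lifts to that cover because $K(ku)$ and $\G$ are connective.

Finally, $R$ is the pullback of
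\[
\prod_pR^\wedge_p\longrightarrow\Big(\prod_pR^\wedge_p\Big)\otimes\Q\longleftarrow R\otimes\Q.
\]
Both rational rings are even, since $\pi_*R$ is even and torsion-free. By Lemma \ref{rational}, there is a $\G$-algebra map $K(ku)\to R\otimes\Q$, and the two resulting $\G$-algebra maps to the middle term are homotopic.
\end{proof}

\subsection{The primes $2$ and $3$}\label{small}

\begin{proposition}\label{vanish}
Let $p$ be any prime, and let $y\in\pi_{2a}\bS$ and $y'\in\pi_{2a'}\bS$ with $a,a'>0$. Then $yy'$ maps to zero in $\pi_*\Ltwo K(ku)$.
\end{proposition}

\begin{proof}
Let $\ell\to ku_{(p)}$ be the Adams summand. By Theorem \ref{quoted}(ii), it suffices to show that $yy'$ vanishes in $\TC(\ell)$. Hahn, Raksit and Wilson \cite{HRW} construct a complete filtration $\mathrm{fil}^w\TC(\ell)$. It is a filtered algebra over the even filtration $\mathrm{fil}^w\bS$, which is the d\'ecalage of the Adams--Novikov filtration. Write its graded pieces as $\Z_p(w)[2w]$. They show in \cite[\S6]{HRW}, for every $p$, that the cohomology of $\Z_p(*)/(p,v_1)$ is a free $\F_p[v_2]$-module concentrated in cohomological degrees $0,1,2,3$.

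The graded object $\Z_p(*)$ is $(p,v_1)$-complete. Indeed, by definition it is a limit of complexes $\pi_{2*}Y^{h\bT}\to\pi_{2*}Y^{t\bT}$ with $Y$ even, connective and $p$-complete, and $v_1$ raises the complete filtration induced by the Whitehead tower of $Y$. Each $\Z_p(w)/(p,v_1^n)$ has cohomology in degrees at most $3$, and the transition maps are surjective on $H^3$. Hence $\Z_p(w)/p$ has cohomology in degrees at most $3$, and in the same way so does $\Z_p(w)$. By completeness, $\mathrm{fil}^w\TC(\ell)$ is $(2w-3)$-connective.

A class in a positive even stem has Adams--Novikov filtration at least $2$. So $y$ lifts to $\mathrm{fil}^{a+1}\bS$ and $y'$ lifts to $\mathrm{fil}^{a'+1}\bS$. The image of $yy'$ therefore lifts to $\pi_{2a+2a'}\mathrm{fil}^{a+a'+2}\TC(\ell)$, which is zero.
\end{proof}

\begin{corollary}\label{nogo}
For $p=2,3$, the unit of $\Ltwo\tmf$ does not factor through the unit of $K(ku)$.
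\end{corollary}

\begin{proof}
A factorisation would extend over $\Ltwo K(ku)$. But $\bar\kappa^2\in\pi_{40}\bS$ is nonzero in $\Ltwo\tmf$ at $p=2$, and $\beta_1^2\in\pi_{20}\bS$ is nonzero in $\Ltwo\tmf$ at $p=3$ \cite{Bauer,TMF}. This contradicts Proposition \ref{vanish}.
\end{proof}

Together with Theorem \ref{main}, this proves Theorem B.

\subsection{Relation to the 2-loop groupoid}

Let $G$ be a finite group. A commuting pair $(g,h)$ determines a principal $G$-bundle $P_{g,h}$ on the standard torus, and every object of the 2-loop groupoid of \cite{Spong} is isomorphic to one of these. A 2-representation $\rho$ of $G$ is classified by a finite $G$-set $S$ and a gerbe
\[
\alpha\in H^3(S_{hG};\Z)\cong H^2(S_{hG};\C^\times).
\]
Its class in $K(ku)^0(BG)$ is the transfer of $\alpha$ along $S_{hG}\to BG$. An equivariant map $s:P_{g,h}\to S$ determines a map from the torus to $S_{hG}$, along which $\alpha$ has a holonomy $\hol_s(\alpha)$. The 2-character of $\rho$ is \cite{GK,Osorno}
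\[
\chi_\rho(P_{g,h})=\sum_{s\in\Map_G(P_{g,h},S)}\hol_s(\alpha).
\]
If $g$ and $h$ have $p$-power order, then each holonomy lies in $\mu_{p^\infty}$.

Let $E$ be one of the Lubin--Tate theories in Lemma \ref{ss}. Hopkins, Kuhn and Ravenel \cite{HKR} associate to a class in $E^0(BG)$ a function on commuting pairs of $p$-power order. Its values lie in a ring $\mathcal L$ with an action of $\GL_2(\Z_p)$, whose invariants are $\pi_0E[1/p]$.

\begin{proposition}\label{character}
There is an embedding $\mu_{p^\infty}\to\mathcal L^\times$ under which, for all $G$ and $\rho$, the character of the image of $\Phi(\rho)$ in $E^0(BG)$ is $(g,h)\mapsto\chi_\rho(P_{g,h})$.
\end{proposition}

\begin{proof}
By the formula for the character of a transfer \cite[Theorem D]{HKR}, we may assume that $S$ is a point. By naturality, we may assume that $G=(\Z/p^r)^2$, that $(g,h)$ is the standard basis, and that $\alpha$ is the generator $\alpha_r$ with holonomy $e^{2\pi i/p^r}$. Let $\zeta_r\in\mathcal L$ be the value of the character of $\gamma(\alpha_r)$ at this pair. Then $\zeta_0=1$, and $\zeta_{r+1}^p=\zeta_r$ by naturality. It remains to show that $\zeta_1\neq1$.

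Suppose that $\zeta_1=1$. The character of $\gamma(\alpha_1)$ is then constant with value $1$. The character map of an abelian group is injective, so $\gamma(\alpha_1)=1$. The completed $E$-homology of $B^2C_p$ is generated as an algebra by the image of the cup product map $BC_p\times BC_p\to B^2C_p$ \cite{RW}. Hence $\gamma$ agrees with the augmentation on this algebra, and $\gamma(\varepsilon)=1$. This contradicts Proposition \ref{primitive}.
\end{proof}

\subsection{Proof that $\gamma$ is primitive}\label{primproof}

We work $p$-locally. Let $Z=\Sigma^\infty K(\Z,3)$ and $Z'$ be the fibres of the left and right vertical maps in \eqref{thom}, and let $g:Z\to Z'$ be the induced map. Both spectra are 2-connected. By the Thom isomorphism and the Hurewicz theorem, $g$ is an isomorphism on $\pi_3\cong\Z_{(p)}$. Let $\iota$ be the generator of $\pi_3Z$.

Through degree $2p+3$, the reduced homology of $K(\Z,3)$ consists of $\Z_{(p)}$ in degree $3$ and $\Z/p$ in degree $2p+1$. The operation $P^1$ is nonzero on the fundamental class, so the second group kills $\alpha_1\iota$ in the Atiyah--Hirzebruch spectral sequence. Thus $\pi_nZ=0$ for $4\leq n\leq2p+2$, and the $v_1$-Bockstein
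\[
\partial:V(1)_{2p+2}Z\longrightarrow\pi_3(Z/p)=\F_p\{\iota\}
\]
is an isomorphism. Let $b$ be the class with $\partial b=\iota$. Up to a unit, its image in $V(1)_*K(ku)$ is the higher Bott element of \cite{Ausoni}.

\begin{proposition}\label{bott}
Let $p\geq5$. Then $\gamma(b)$ is a unit multiple of $\Eis_{p+1}$ in $V(1)_*\tmf=\F_p[c_4,c_6]/(\Eis_{p-1})$. It is nonzero at every supersingular curve, and $V(1)_*\tmf$ is free of rank $(p^2-1)/24$ over $\F_p[\gamma(b)]$.
\end{proposition}

\begin{proof}
At these primes, $\MString$ and $\MSpin$ are sums of even suspensions of $BP$; see \cite{Hovey}. So the image of $b$ in $V(1)_*\MString$ lifts to some $m\in\pi_{2p+2}(\MString)/p$. By \eqref{thom}, $m$ vanishes in $V(1)_*\MSpin$. Its image in $\pi_*(\MSpin)/p$ is therefore $v_1z$ for some $z\in\pi_4(\MSpin)/p\cong\F_p$.

We claim that $z\neq0$. Otherwise $m$ lifts to a class $m'\in\pi_{2p+2}(Z'/p)$. Since $V(1)_{2p+3}\MSpin=0$, the map $V(1)_{2p+2}Z'\to V(1)_{2p+2}\MString$ is injective. So $g(b)$ is the reduction of $m'$, and $g(\iota)=\partial g(b)=0$ modulo $p$. This is a contradiction.

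The Witten genus is induced by a map of spectra $\MSpin\to KU[[q]]$, and $v_1$ acts on $KU/p$ as a power of the Bott class. The Witten genus of a $K3$ surface, which generates $\pi_4\MSpin$, is $2\Eis_2(q)$. So the image of $m$ in $\pi_{2p+2}(\tmf)/p$ is a modular form of weight $p+1$ whose $q$-expansion is a unit multiple of $\Eis_2(q)$. We have $\Eis_2(q)\equiv\Eis_{p+1}(q)$ modulo $p$, and the first claim follows from the $q$-expansion principle.

The forms $\Eis_{p-1}$ and $\Eis_{p+1}$ are coprime in $\F_p[c_4,c_6]$ \cite[\S3]{SD}, and the zeros of $\Eis_{p-1}$ are the supersingular curves. This gives the second claim. It also shows that the two forms are a regular sequence, so the module is free of rank $(p-1)(p+1)/(4\cdot6)$.
\end{proof}

\begin{proposition}\label{primitive}
For every odd prime $p$, the map $\gamma:\G\to\Ltwo\tmf$ is primitive.
\end{proposition}

\begin{proof}
Let $p\geq5$. It suffices to consider the composite to each Lubin--Tate theory $E$ in Lemma \ref{ss}. If this is not primitive, then it factors through $[p]$ by Lemma \ref{divide}. We have $[p]_*b=0$, since its Bockstein is $p\iota=0$. So $\gamma(b)$ vanishes in $V(1)_*E$, contrary to Proposition \ref{bott}.

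Let $p=3$. Then $\pi_0\Ltwo\tmf$ is local, and $\pi_3\Ltwo\tmf\cong\Z/3$ is generated by the image of $\pi_3\bS=\pi_3\MString$ \cite{Bauer,TMF}. Since $\pi_3\MSpin=0$, the class $\iota$ maps to a generator of $\pi_3\MString$, and so $\gamma(\iota)$ is not divisible by $3$. But $[3]_*\iota=3\iota$. Hence $\gamma$ does not factor through $[3]$, and it is primitive by Lemma \ref{divide}.
\end{proof}

\begin{remark}
Ausoni proved that $b^{p-1}=-v_2$ in $V(1)_*K(ku)$ for $p\geq5$ \cite{Ausoni}. Applying $\Phi$ gives $\Eis_{p+1}^{p-1}\equiv-v_2$ modulo $(p,\Eis_{p-1})$. This is the supersingular congruence of Baker \cite{Baker}, which is thus the image of a relation among 2-vector bundles.
\end{remark}

\end{document}
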